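\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}

\title{Spectral classification of analytic Liouville tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We find all isospectral pairs of real-analytic Liouville metrics
$(f_1(x)+f_2(y))(\dd x^2+\dd y^2)$ on the two-torus. Two such metrics have the same
Laplace spectrum if and only if they are isometric, or become isometric when
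$f_1(x)$ is replaced by $f_1(-x)$ in one of them. There is no assumption of genericity,
of non-degeneracy, or of simplicity of the length spectrum. For rectangular lattices and
for tori of revolution the spectrum therefore determines the metric within this class,
while oblique lattices carry analytic metrics that are isospectral and not isometric.
On the way we show that an analytic periodic potential is determined by its WKB series
up to translation and reflection.
\end{abstract}

\section{Introduction}

Liouville metrics are the classical source of integrable geodesic flows on the torus.
They have the form
\begin{equation}\label{metric}
  \dd s^2=\bigl(f_1(x)+f_2(y)\bigr)(\dd x^2+\dd y^2)\qquad\text{on }\R^2/\Gamma ,
\end{equation}
where $\Gamma$ is a lattice. Every metric on the two-torus with an additional integral
that is linear or quadratic in the momenta can be written in this way
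\cite{Kol,BN,BF}. The Laplace operator separates along with the geodesic flow. Its
eigenvalues were studied in detail by Kosygin, Minasov and Sinai \cite{KMS}.

Here we consider the inverse problem, and ask which analytic Liouville tori have the same
eigenvalues.

For spheres of revolution the corresponding question has a long history.
Br\"uning and Heintze \cite{BH} treated mirror symmetric surfaces, and Gurarie \cite{Gur}
worked with the joint spectrum of the Laplacian and the angular momentum.
Zelditch \cite{Zel} proved that the spectrum alone distinguishes analytic spheres of
revolution that have a single equator, satisfy a twist condition, and have simple length
spectrum. He points out that these hypotheses exclude Liouville tori, and names the lack of
global action-angle variables as the main obstacle to an extension.
The closest work on Liouville tori is that of Henheik, Kaloshin, Li and Vig \cite{HKLV}.
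For a generic Liouville metric on $\R^2/\Z^2$ they show that an isospectral conformal
deformation which is affine in the parameter is trivial. For a class of analytic deformations
they show that $f_1$ and $f_2$ can only change by rearrangement and by adding opposite constants.
They also show that this is exactly the ambiguity left by the marked lengths of the rotating
geodesics; see \cite{AM} for a related result on spheres. They conjecture that a metric which
is close to a Liouville metric and isospectral to it is isometric to it.

Denote the torus \eqref{metric} by $M$, and let $M^*$ be the torus obtained by replacing
$f_1(x)$ by $f_1(-x)$ while keeping $f_2$ and $\Gamma$. Our main result,
Theorem~\ref{main}, says that for real-analytic Liouville tori $M$ and $\tilde M$
\begin{equation}\label{result}
  \operatorname{Spec}\tilde M=\operatorname{Spec}M
  \quad\Longleftrightarrow\quad
  \tilde M\text{ is isometric to }M\text{ or to }M^* .
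\end{equation}
The two tori need not be close, nor in the same conformal class. The $f_i$ may have any
number of critical points, degenerate or not, and critical values may coincide.
When $\Gamma$ is rectangular with sides along the axes, $M^*$ is isometric to $M$. Thus the
conjecture of \cite{HKLV} holds globally within the class of analytic Liouville tori. For oblique
lattices $M$ and $M^*$ can be different.

The main object in the proof is the curve traced out by the two actions along a family of
invariant tori of unit energy. The spectrum does not say which family an eigenvalue or a length
belongs to, and contributions of different families to the wave trace may cancel. The usual remedy
is to assume that lengths do not coincide. We count the coincidences instead, using theorems of
Pila and Wilkie \cite{PW,Pila} and of Heath-Brown \cite{HB} on rational points. It turns out that they
are rare unless two action curves are related by a linear map. Such a map has to respect the
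singularity of the action at a separatrix, and this isolates the families in which both
coordinates rotate. The wave trace then gives their actions to all orders of the WKB expansion.
For an analytic potential this formal series fixes the exact band spectrum of Hill's equation,
from which $f_1$ and $f_2$ are recovered.

\section{Liouville Tori}

Throughout $f_1$ and $f_2$ are real-analytic, and $f_1(x)+f_2(y)$ is positive and
$\Gamma$-periodic. We write $M=M(f_1,f_2,\Gamma)$, and $|\Gamma|$ for the Euclidean area of a
fundamental domain. For $\gamma\in\Gamma$ the function
$f_1(x+\gamma_1)-f_1(x)=f_2(y)-f_2(y+\gamma_2)$ is constant, and it vanishes because $f_1$ is
bounded. Hence each $f_i$ is periodic, possibly constant. By scaling the coordinates and
moving a constant from $f_1$ to $f_2$ we arrange that
\begin{equation}\label{norm}
  \min f_1=\min f_2=1 .
\end{equation}
Let $\cS$ be the group of the four matrices $\operatorname{diag}(\pm1,\pm1)$, let
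$\tau(x,y)=(y,x)$, and let $\cD=\cS\cup\cS\tau$ be the symmetry group of the square.
The torus $\tau M=M(f_2,f_1,\tau\Gamma)$ is isometric to $M$. With
$\sigma_0=\operatorname{diag}(-1,1)$ the torus $M^*$ is isometric to
$M(f_1,f_2,\sigma_0\Gamma)$, and we use it in this form.

The geodesic flow has the integral $c=(f_1\eta^2-f_2\xi^2)/(\xi^2+\eta^2)$, where $\xi,\eta$ are
the momenta. On the unit cotangent bundle
\begin{equation}\label{sepcl}
  \xi^2=f_1(x)-c,\qquad \eta^2=f_2(y)+c .
\end{equation}
The quantum integral is
\[
  Q=\frac{f_2\,\partial_x^2-f_1\,\partial_y^2}{f_1+f_2}=\partial_x^2-f_1\Delta .
\]
It is symmetric. On the eigenspace $-\Delta u=\lambda^2u$ it acts as $\partial_x^2+\lambda^2f_1$, and
so it preserves this eigenspace. The joint eigenfunctions with $Qu=\mu u$ are the
$\Gamma$-periodic solutions of
\begin{equation}\label{sepqu}
  u_{xx}+(\lambda^2f_1-\mu)u=0,\qquad u_{yy}+(\lambda^2f_2+\mu)u=0 .
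\end{equation}
For $\lambda>0$ we put $\mu=\lambda^2c$ and call $(\lambda,c)$ a joint eigenvalue.
This already gives one half of \eqref{result}.

\begin{lem}\label{partner}
The tori $M$ and $M^*$ are isospectral.
\end{lem}
\begin{proof}
If $f_1$ is constant they are isometric. Otherwise let $V_1,V_2$ be the two-dimensional solution
spaces of the two ordinary differential equations in \eqref{sepqu}. The joint eigenspace is the
space of $\Gamma$-invariant vectors in $V_1\otimes V_2$. An element $\gamma\in\Gamma$ acts as
$T^{\gamma_1/t_1}\otimes T_2(\gamma_2)$, where $t_1$ is the least period of $f_1$, $T$ is the
monodromy of the first equation, and $T_2(\gamma_2)$ is translation on $V_2$. For
$\sigma_0\gamma$ the matrix $T$ is replaced by $T^{-1}$. Since $T\in SL(2,\C)$ is conjugate to its
inverse, the two spaces of invariants have the same dimension for every $(\lambda,\mu)$.
\end{proof}

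In sections~\ref{sec:action} to \ref{sec:quantum} all tori are non-flat, so that $f_1$ and $f_2$ are not
both constant. A second torus, which may be equal to $M$, is denoted by
$\tilde M=M(\tilde f_1,\tilde f_2,\tilde\Gamma)$.

\section{Action Curves}\label{sec:action}

Let $\langle\,\cdot\,\rangle$ be the mean value of a periodic function. For $f$ with $\min f=1$ define
\[
  a_f(c)=\bigl\langle\sqrt{f-c}\,\bigr\rangle,\qquad c\in\C\setminus[1,\infty),
\]
using the principal branch. Then $\operatorname{Re}a_f'<0$, and
\begin{equation}\label{infty}
  a_f(c)=\sqrt{-c}\,\Bigl(1-\frac{\langle f\rangle}{2c}+\dots\Bigr)
\end{equation}
is a convergent expansion for large $|c|$.

By \eqref{sepcl} there are two kinds of families of invariant tori. Each family has a lattice of
cycles $\Lambda$ and an \emph{action curve} $b(c)\in\R^2$, such that the integral of
$\xi\,\dd x+\eta\,\dd y$ over the cycle $n\in\Lambda$ is $n\cdot b(c)$.

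For $-1<c<1$ there are four \emph{rotational} families, labelled by the signs $\sigma\in\cS$ of
$(\xi,\eta)$. They have $\Lambda=\Gamma$ and $b=\sigma a$, where
\[
  a(c)=\bigl(a_1(c),a_2(c)\bigr)=\bigl(a_{f_1}(c),\,a_{f_2}(-c)\bigr) .
\]
We say that $\tilde M$ has \emph{the same actions} as $M$ if $\tilde a(c)=a(c)$ for all $c$.

For $c>1$ a \emph{well} is a component $W$ of $\{f_1>c\}$ with $f_1'\ne0$ at both end points.
Following a well over a maximal interval of $c$, with a fixed sign of $\eta$, gives a
\emph{librational} family. Orienting the cycles along the motion we have $\Lambda=\Z^2$ and
\[
  b(c)=\bigl(S_W(c),\ l\,a_{f_2}(-c)\bigr),\qquad S_W(c)=2\int_W\sqrt{f_1-c}\,\dd x ,
\]
where $(0,l)$ with $l>0$ generates $\Gamma\cap(\{0\}\times\R)$. At the lower end of the interval an
end point of $W$ reaches a critical point of $f_1$, since otherwise the family would continue.
For $c<-1$ there are librational families with $x$ and $y$ interchanged. They are treated in the same
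way and will not be mentioned separately. By analyticity the number of families is finite.

Consider an end $c\to c_0$ of an arc with components $u(c)$ and $v(c)$, in either order.
We call the end \emph{singular} if $v$ is analytic at $c_0$ with $v(c_0)v'(c_0)\neq0$, while
\begin{equation}\label{sing}
  |u'(c)|\to\infty,\qquad u(c)-u(c_0)=o\bigl(|c-c_0|^{1/2}\bigr) .
\end{equation}
The end $c=1$ of $a$ is singular if $f_1$ is not constant, and the end $c=-1$ is singular if $f_2$ is
not constant. The lower end of every librational curve is singular. Indeed, the first condition
in \eqref{sing} follows from Fatou's lemma, because $(f-c_0)^{-1/2}$ is not integrable at a critical
point on the level $c_0$. The second follows by dominated convergence from
$\bigl|\sqrt{(f-c)_+}-\sqrt{(f-c_0)_+}\,\bigr|\le|c-c_0|^{1/2}$.

At a singular end the tangent line is $v=v(c_0)$. The arc \emph{cannot be continued} through this
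end as a regular analytic curve. On such a curve we would have $v-v(c_0)=O((u-u(c_0))^2)$, which
contradicts \eqref{sing}. Comparing a singular action with a regular one is the usual device in the
semi-global classification of integrable systems, see e.g.\ \cite{VN,Dul}. We only need the crude
estimate \eqref{sing}, which is why degenerate critical points do no harm.

We now determine the linear relations between action curves. The case $\alpha=\beta=1$ of the
following lemma is essentially the rearrangement theorem of \cite{HKLV}, where it is also proved
by continuing a reparametrisation to complex $c$.

\begin{lem}\label{diag}
If $A=\operatorname{diag}(\alpha,\beta)$ with $\alpha,\beta>0$ maps an open piece of the curve
$\tilde a$ into the curve $a$, then $\alpha=\beta=1$ and $\tilde M$ has the same actions as $M$.
\end{lem}
\begin{proof}
The function $a$ maps the upper half plane $\HH$ into
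\[
  \Omega=\{z\in\C^2:\ \operatorname{Im}z_1<0<\operatorname{Im}z_2\} .
\]
It is an injective immersion, because $\operatorname{Re}a_1'<0$ and $\HH$ is convex. It extends
continuously to the real axis. There $a_1$ is real exactly for $c\le1$, and $a_2$ is real exactly for
$c\ge-1$. Together with \eqref{infty} this shows that $a:\HH\to\Omega$ is proper. Thus $a(\HH)$ is a
closed connected complex submanifold of $\Omega$, and so is $A\tilde a(\HH)$.

By assumption $A\tilde a=a\circ\phi$ on some real interval, with $\phi$ analytic and increasing. The two
submanifolds therefore share an open set, and so they coincide. Hence $\phi$ extends to an automorphism
of $\HH$ that fixes $\infty$, that is, to a real affine map. The description of the boundary values gives
$\phi(\pm1)=\pm1$. So $\phi$ is the identity, and \eqref{infty} gives $\alpha=\beta=1$.
\end{proof}

Call $\rho\in\cD$ \emph{admissible} if either $\rho\in\cS$ and $\tilde M$ has the same actions as $M$, or
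$\rho\in\cS\tau$ and $\tau\tilde M$ has the same actions as $M$.

\begin{lem}\label{linear}
Suppose that $A\in GL(2,\R)$ maps an open piece of the action curve of a family of $\tilde M$ into the
curve $a$. Then the family is rotational and $A$ is admissible.
\end{lem}
\begin{proof}
Composing $A$ with elements of $\cD$, we may assume that $f_1$ and $\tilde f_1$ are not constant, and that
the family has $\sigma=1$ if it is rotational. If $f_2$ is not constant let $\cR$ be the curve $a$.
If $f_2\equiv1$ let $\cR$ be its continuation
\[
  \bigl(a_{f_1}(\eta^2-1),\,\eta\bigr),\qquad |\eta|<\sqrt2 .
\]
In both cases $\cR$ is an embedded analytic arc with two singular ends. For a rotational family
of $\tilde M$ define $\cB$ in the same way. For a librational family let $\cB$ be its action curve.

Follow the regular analytic arc $A\cB$ away from the given piece. By the identity theorem it cannot leave
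$\cR$ at an interior point of $\cR$. No point of $A\cB$ reached in this way is an end of $\cR$, since $\cR$
cannot be continued. Hence $A\cB\subset\cR$. A singular end of $\cB$ is not mapped to an interior point of $\cR$,
since $\cB$ cannot be continued either. So $A$ maps each singular end of $\cB$, with its tangent line, to
an end of $\cR$ with its tangent line.

At a singular end let $\ell=v/v(c_0)$ be the linear form that equals $1$ on the tangent line.
Because $a_1$ decreases and $a_2$ increases, we have $\ell<1$ on $\cR$ for both of its ends. For the lower end
of a librational curve $\ell=a_{\tilde f_2}(-c)/a_{\tilde f_2}(-c_0)>1$ along the curve. Thus the family is not
librational, and $A\cB=\cR$.

The two end tangents of $\cR$ are of the form $z_1=\text{const}>0$ and $z_2=\text{const}>0$ if $f_2$ is not
constant. They are the parallel lines $z_2=\pm\sqrt2$ if $f_2\equiv1$. So $\cB$ and $\cR$ are of the same
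type. For the first type $A$ or $A\tau$ is a positive diagonal matrix, and lemma~\ref{diag} applies
to $\tilde M$ or to $\tau\tilde M$. For the second type $Az=(\alpha z_1+\gamma z_2,\pm z_2)$. Both arcs are
graphs of positive even functions of $z_2$, hence $\gamma=0$ and $\alpha>0$. Now
lemma~\ref{diag} applies to $\operatorname{diag}(\alpha,1)$.
\end{proof}

\section{Coincidences in the Length Spectrum}

The frequency vector $\omega(c)$ of a family is determined by $\omega\cdot b=1$ and $\omega\cdot b'=0$.
The torus with parameter $c$ carries closed geodesics in the class $n\in\Lambda$ if and only if $n$ is a
positive multiple of $\omega(c)$. Their length is $n\cdot b(c)$. Iterated geodesics are always included.

The actions are, up to constant factors, areas of the members of bounded subanalytic families of plane sets.
By \cite{CLR} such functions are definable in the structure $\R_{\mathrm{an},\exp}$, which is o-minimal \cite{vdDM}.
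No action curve is straight, since each has a singular end. So each has finitely many points of zero
curvature, and we cut it into \emph{pieces} at these points. On a piece $\beta$ the direction of $\omega$ is strictly
monotone and sweeps out an open sector $K_\beta$. The length
\[
  L_\beta(n)=n\cdot b(c(n)),\qquad \nabla L_\beta(n)=b(c(n)),\qquad n\in K_\beta ,
\]
is analytic, definable, and homogeneous of degree one. Its level curves have non-zero curvature.

We also have $|n|\le C L_\beta(n)$, which means that $\omega$ is bounded. For rotational families this follows
from $f_1+f_2\ge2$. For a librational curve $b=(u,v)$ the quantities $u,v,-u',v'$ are positive, so that
$0<\omega_1\le v'/(v|u'|)$ and $0<\omega_2\le1/v$. Here $1/v$ and $v'$ are bounded. Moreover
$|u'|=\int_W(f_1-c)^{-1/2}\dd x$ is bounded below, because $f_1-c\le|W|^2\max|f_1''|$ on $W$.

The curve $a$ of $M$ is a single piece, since $a_1'<0<a_2'$ and $a_1'',a_2''<0$. As $a_1'\to-\infty$ for $c\to1$ and
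$a_2'\to\infty$ for $c\to-1$, its sector is the whole open positive quadrant $K$. We write $L$ for its length
function. A vector $n\in K$ is called \emph{good} for $\tilde M$ if $n_1\ne n_2$ and every closed geodesic of
$\tilde M$ of length $L(n)$ is rotational, with class $\rho n$ for some admissible $\rho$.

To show that most vectors are good we use three results on rational points of $\PP^3$. The height of such
a point is the largest modulus of its coprime integer coordinates. Let $\eps>0$.
\begin{itemize}
\item[(a)] \cite{PW}, \cite[Theorem 3.6]{Pila}. For a definable set $X$ there is a number $d$ such that the rational
points of $X$ of height at most $N$ lie in $O(N^\eps)$ blocks. A block is a connected definable submanifold
contained in $X$, which lies in an algebraic set of the same dimension and of degree at most $d$.
\item[(b)] \cite[Theorem 5]{HB}. An irreducible curve of degree $d\ge2$ has $O(N^{2/d+\eps})$ rational points of
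height at most $N$. The constant depends only on $d$ and $\eps$.
\item[(c)] \cite[Theorem 7]{HB}. An absolutely irreducible surface of degree at least $3$ defined over $\Q$ has
$O(N^{52/27+\eps})$ rational points of height at most $N$ that do not lie on a line contained in the surface.
\end{itemize}

\begin{theo}\label{count}
Let $\Lambda_0\subset\R^2$ be any lattice. The number of $n\in\Lambda_0\cap K$ with $|n|\le N$ that are not good
for $\tilde M$ is $o(N^2)$.
\end{theo}
\begin{proof}
A geodesic of $\tilde M$ that belongs to no family is either a coordinate line, or is asymptotic to one and
hence not closed. The closed geodesics among the coordinate lines have finitely many primitive lengths.
The same is true on the finitely many tori at which the action curves were cut. The vectors $n$ for which $L(n)$ is a
multiple of one of these lengths lie on $O(N)$ strictly convex arcs of length $O(N)$. Each arc contains
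$O(N^{2/3})$ lattice points \cite{Jar}. These vectors are negligible, and so are those with $n_1=n_2$.

Now fix a piece $\beta$ of a family of $\tilde M$, with lattice $\Lambda$. Identify $\Lambda_0\times\Lambda$ with $\Z^4$
and put
\[
  X=\{[n:m]\in\PP^3(\R):\ n\in K,\ m\in K_\beta,\ L(n)=L_\beta(m)\} .
\]
This is a connected, definable, analytic surface. Let $X_0$ be the union of the open line segments contained in $X$.

Suppose that $[n:m]\in X_0$. Then the equation of $X$ holds near $(n,m)$ on a two-dimensional subspace of $\R^4$.
Neither $L$ nor $L_\beta$ is constant on a segment, so this subspace is the graph of some $B\in GL(2,\R)$.
Thus $m=Bn$ and $L_\beta\circ B=L$ near $n$. Taking gradients shows that $B^t$ maps an open piece of the action
curve into $a$. By lemma~\ref{linear} the family is rotational and $B^t$ is admissible, and then so is $B$. The points of
$X_0$ therefore only produce coincidences that are allowed for good vectors.

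We claim that $X\setminus X_0$ has $O(N^{2-\delta})$ rational points of height at most $N$, for some
$0<\delta<1$. Since $|m|\le C|n|$, the number of pairs $(n,m)$ above these points with $|n|\le N$ is then
$O(\sum_{k\ge1}(N/k)^{2-\delta})=O(N^{2-\delta})$, and the theorem follows.

Assume first that $X$ is not contained in an algebraic surface. By the identity theorem no open part of $X$ is, and so
the blocks in (a) have dimension at most one. Consider a one-dimensional block, lying in a curve $Z$ of bounded
degree. The number of singular points of $Z$ is bounded. By (b) the components that are not lines contribute
$O(N^{1+\eps})$ points. Near any other of its points the block is a line segment, so that point is in $X_0$.
In total we get $O(N^{1+2\eps})$.

Now assume that $X$ lies in an algebraic surface $Y$, which we may take to be absolutely irreducible.
If $\deg Y\le2$, then fixing a suitable $m$ shows that the level curves of $L$ are arcs of conics. The dual curve $a$ is then
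an arc of a non-singular conic, which is impossible because $a$ has a singular end. So $\deg Y\geq3$.
For any fixed algebraic curve $Z$ the set $Z\cap(X\setminus X_0)$ has $O(N^{1+\eps})$ rational points of height at most $N$.
This follows from (b) and from the fact that a line meets $X\setminus X_0$ in a finite set, by o-minimality. If $Y$ is not defined
over $\Q$, its rational points lie on such a curve and we are done. Otherwise choose $Z$ to contain the singular points
of $Y$ and all points that lie on two distinct lines of $Y$. This is possible because only planes and quadrics are doubly
ruled. If a point of $X\setminus Z$ lies on a line of $Y$, this line is unique and hence real. Near the point $X$ coincides
with $Y(\R)$, so the point is in $X_0$. The remaining points are counted by (c).
\end{proof}

\section{Quantum Actions}\label{sec:quantum}

Put $q=f-c$. The equation $u''+\lambda^2qu=0$ has the formal solutions $p^{-1/2}\exp(\pm\ii\int p\,\dd x)$, where
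\begin{equation}\label{wkb}
  p^2=\lambda^2q+p^{1/2}\bigl(p^{-1/2}\bigr)'',\qquad p=\sum_{k\ge0}\lambda^{1-2k}p_k,\qquad p_0=\sqrt q .
\end{equation}
By induction, $p_k$ for $k\ge1$ is a linear combination of terms $q^{1/2-k-r}f^{(j_1)}\cdots f^{(j_r)}$ with $r\ge1$
and all $j_i\ge1$. The \emph{quantum action} of $f$ is the formal series
\[
  I_f(c,\lambda)=\langle p\rangle=\lambda\,a_f(c)+\sum_{k\ge1}\lambda^{1-2k}a_{f,k}(c) .
\]
The coefficients are holomorphic on $\C\setminus[1,\infty)$, and
\begin{equation}\label{decay}
  a_{f,k}(c)=O\bigl(|c|^{-k-1/2}\bigr)\qquad(c\to\infty,\ k\ge1) .
\end{equation}
For the torus $M$ we put $I(c,\lambda)=(I_{f_1}(c,\lambda),I_{f_2}(-c,\lambda))$. Where a function is needed,
a formal series stands for a smooth symbol with that expansion.

We use the Bohr--Sommerfeld rule in the following form \cite{CdV80,KMS}, see Appendix~\ref{app:BS}.
For $c$ in a compact part of $(-1,1)$ and large $\lambda$, the joint eigenvalues are given with multiplicity and up to
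$O(\lambda^{-\infty})$ by the solutions of
\begin{equation}\label{BS}
  \sigma I(c,\lambda)\in2\pi\Gamma^\vee .
\end{equation}
Here $\Gamma^\vee$ is the dual lattice, and each $\sigma\in\cS$ contributes its own set of solutions.

For $n\in K$ let $w_\Gamma(n)=\#\{\sigma\in\cS:\sigma n\in\Gamma\}$. Let $U(n,\lambda)$ be the stationary phase expansion of
\begin{equation}\label{U}
  \int e^{\ii\,n\cdot I(c,\lambda)}\,\Bigl|\det\frac{\partial I}{\partial(c,\lambda)}\Bigr|\,\dd c
\end{equation}
at the non-degenerate critical point $c(n)$ of $n\cdot a(c)$. Denote the eigenvalues of $-\Delta$ by $\lambda_k^2$.
The next lemma is the trace formula of Berry and Tabor \cite{BT} to all orders, compare \cite{Zel}.

\begin{lem}\label{trace}
Suppose that every closed geodesic of $M$ of length $t_0>0$ is rotational. Let
$\hat\psi(t)=\int\psi(z)e^{-\ii tz}\dd z$ be smooth, equal to $1$ near $t_0$, and supported sufficiently close to $t_0$.
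Then as $\lambda\to\infty$
\[
  \sum_k\psi(\lambda-\lambda_k)\sim\frac{|\Gamma|}{4\pi^2}\sum_{n\in K,\ L(n)=t_0}w_\Gamma(n)\,U(n,\lambda) .
\]
\end{lem}
\begin{proof}
Choose $\chi\in C_c^\infty(-1,1)$ equal to $1$ near the finitely many values of $c$ taken on closed geodesics of length $t_0$.
The operator $\hat c=Q(-\Delta)^{-1}$, set to zero on constants, is a self-adjoint pseudodifferential operator of order zero
with principal symbol $c$. Hence $1-\chi(\hat c)$ is pseudodifferential \cite[chapter XII]{Tay}, and it is smoothing
microlocally near these geodesics. The wave front set of the wave group is the graph of the geodesic flow \cite{DG}.
So the trace of $(1-\chi(\hat c))\exp(-\ii t\sqrt{-\Delta})$ is smooth near $t_0$, and up to $O(\lambda^{-\infty})$ we may
insert the factor $\chi(c)$ in the sum.

Now use \eqref{BS} and Poisson summation. The result is $|\Gamma|/4\pi^2$ times a sum over $\sigma\in\cS$ and
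$n\in\sigma\Gamma$. Each term is the convolution in $\lambda$ of $\psi$ with the integral \eqref{U}, in which $\chi$
and a cut-off to large $\lambda$ are inserted. In the variables $I$ and $t$ the phase is
$n\cdot I+t(\lambda-\lambda(I))$. For large $|n|$ its $I$-gradient is at least $|n|/2$, so these terms add up to
$O(\lambda^{-\infty})$. By stationary phase each of the finitely many other integrals is either negligible or of the form
$e^{\ii t_1\lambda}$ times a symbol, with $t_1=0$ for $n=0$ and $t_1=\pm L(\pm n)$ for $\pm n\in K$. Up to
$O(\lambda^{-\infty})$, convolution with $\psi$ reproduces such a term if $t_1=t_0$ and removes it if
$t_1\notin\operatorname{supp}\hat\psi$.
\end{proof}

Now let $M$ and $\tilde M$ be isospectral. Write $M_1,\dots,M_4$ for $M$, $\tau M$, $\tilde M$, $\tau\tilde M$, and
$\Gamma_j$, $I_j$, $U_j$ for the corresponding objects. Put $w_j=w_{\Gamma_j}$ for $j=1,2$ and $w_j=-w_{\Gamma_j}$
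for $j=3,4$. Let $\cJ$ be the set of $j$ for which $M_j$ has the same actions as $M$, and let $\cJ_0\subset\cJ$ be the set
of $j$ for which $I_j=I_1$.

The area $|\Gamma|(\langle f_1\rangle+\langle f_2\rangle)$ is a spectral invariant, and by \eqref{infty} the actions
determine the $\langle f_i\rangle$. Therefore
\begin{equation}\label{covol}
  |\Gamma_j|=|\Gamma|\qquad(j\in\cJ) .
\end{equation}
If $n$ is good for both $M$ and $\tilde M$, we can apply lemma~\ref{trace} with $t_0=L(n)$ to both tori. The class
$\tau n$ contributes to a torus in the same way as the class $n$ contributes to its image under $\tau$. We obtain
\begin{equation}\label{identity}
  \sum_{j\in\cJ}w_j(n)\,U_j(n,\lambda)=0 .
\end{equation}
Terms with different quantum actions cannot cancel in this identity.

\begin{lem}\label{weights}
For every lattice $\Lambda_0$ we have $\sum_{j\in\cJ_0}w_j(n)=0$ for all $n\in\Lambda_0\cap K$ outside a set of density zero.
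\end{lem}
\begin{proof}
The vector $(w_j(n))_{j\in\cJ}$ takes finitely many values. It is enough to consider a value $(w_j)$ that is taken on a set
of positive upper density. By Theorem~\ref{count}, $\sum w_jU_j(n,\lambda)=0$ on such a set.

Replace $n$ by $sn$ in \eqref{U}, and apply stationary phase with large parameter $s\lambda$, treating $\lambda^{-2}$ as a
formal parameter. This gives
\begin{equation}\label{scaling}
  U_j(sn,\lambda)=(\lambda/s)^{1/2}\,e^{\ii s\lambda L(n)}\,e^{\ii s\Psi_j(n,\lambda)}\,B_j .
\end{equation}
Here $\lambda L(n)+\Psi_j$ is the formal critical value of $n\cdot I_j$, so that $\Psi_j=O(\lambda^{-1})$. The factor
$B_j$ is a power series in $(s\lambda)^{-1}$ and $\lambda^{-2}$. Its constant term is non-zero and is the same for all
$j\in\cJ$. All coefficients are analytic in $n\in K$.

It follows that each coefficient of the series $e^{-\ii\lambda L(n)}\sum w_jU_j(n,\lambda)$ is a finite sum of homogeneous
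analytic functions on $K$. If such a sum is not identically zero, its zeros in $\Lambda_0$ have density zero. Indeed, the term of highest
degree vanishes on a discrete set of rays only, and it dominates for large $|n|$ outside sectors of arbitrarily small
total angle. Hence $\sum w_jU_j=0$ for all $n\in K$.

Fix $n$ such that $\Psi_i(n,\cdot)=\Psi_j(n,\cdot)$ only if $\Psi_i\equiv\Psi_j$. Collecting the terms with equal $\Psi$ we get
\begin{equation}\label{relation}
  \sum_\Psi e^{\ii s\Psi}C_\Psi=0,\qquad C_\Psi\in\C[s^{-1}][[\lambda^{-1}]] ,
\end{equation}
as an identity in $\C[s,s^{-1}][[\lambda^{-1}]]$. We claim that all $C_\Psi$ vanish. If not, take a non-trivial relation of the form
\eqref{relation} with the fewest terms. It has at least two. Differentiate it with respect to $s$, and eliminate one term $\Phi$.
This gives a shorter relation with coefficients
\[
  C_\Phi\,\partial_sC_\Psi-C_\Psi\,\partial_sC_\Phi+\ii(\Psi-\Phi)\,C_\Phi C_\Psi .
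\]
They are non-zero, because in the integral domain $\C[[\lambda^{-1}]][[s^{-1}]]$ the last term has lower order in $s^{-1}$ than
the first two. This contradiction proves the claim. The constant term of $C_{\Psi_1}$ now shows that the sum of the $w_j$ with
$\Psi_j\equiv\Psi_1$ is zero.

It remains to show that $\Psi_j\equiv\Psi_1$ implies $I_j=I_1$. Suppose that $I_j-I_1$ starts with the term
$\lambda^{1-2k}(\delta_1(c),\delta_2(c))$, where $k\ge1$. The coefficient of $\lambda^{1-2k}$ in $\Psi_j-\Psi_1$ is
$n\cdot\delta(c(n))$, so it vanishes for all $n\in K$. Since also $n\cdot a'(c(n))=0$, we find
\[
  \delta_1(c)/a_1'(c)=\delta_2(c)/a_2'(c),\qquad -1<c<1 .
\]
The left side is holomorphic on $\C\setminus[1,\infty)$, and the right side on $\C\setminus(-\infty,-1]$. Together they define an
entire function, which tends to zero at infinity by \eqref{infty} and \eqref{decay}. So $\delta=0$, a contradiction.
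\end{proof}

\section{Hill's Equation}

The quantum action is an average over a period, so it does not visibly separate the wells of $f$. For analytic $f$ it
nevertheless contains complete information.

\begin{theo}\label{hill}
Let $f$ and $\tilde f$ be real-analytic periodic functions with minimum $1$. If $I_f=I_{\tilde f}$, then
$\tilde f(x)=f(x_0\pm x)$ for some $x_0$ and some choice of sign.
\end{theo}
\begin{proof}
\emph{The exact spectrum.} We first show that for every $\lambda>0$ the operators $\partial^2+\lambda^2f$ and
$\partial^2+\lambda^2\tilde f$ on $L^2(\R)$ have the same spectrum. The argument is the moment problem for the
KdV integrals, compare \cite{MT}. Fix $\lambda$ and a constant $\kappa$ larger than $\lambda^2f$ and $\lambda^2\tilde f$.
For $z\in\HH$ the equation
\[
  -u''+(\kappa-\lambda^2f)u=z^2u
\]
has a solution equal to $e^{\ii k(z)x}$ times a periodic function, where the quasi-momentum $k$ is holomorphic with
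$\operatorname{Im}k>0$. It has the representation \cite{MO}
\[
  k(z)=z+\frac1\pi\int_\R\frac{g(s)}{s-z}\,\dd s ,\qquad g(s)=\operatorname{Im}k(s+\ii0) .
\]
The function $g\ge0$ is bounded and continuous, and it vanishes exactly when $s^2$ is in the spectrum of
$-\partial^2+\kappa-\lambda^2f$. In the variable $s$ the $m$-th gap lies at distance $O(m)$ from the origin.
For an analytic potential its length is exponentially small in $m$ \cite{Tru}. Thus $\int e^{\eps|s|}g\,\dd s<\infty$
for some $\eps>0$, and $g$ is determined by its moments.

The moments are the coefficients of the asymptotic expansion of $k(z)$ along the ray $\arg z=\pi/4$, up to a constant factor.
This is the usual high energy expansion, namely the mean value of the formal solution $p=z+O(z^{-1})$ of the
differential equation in \eqref{wkb} with $\lambda^2c=\kappa-z^2$. It is obtained by re-expanding $I_f$ in powers of $z^{-1}$, and by
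\eqref{decay} only finitely many terms contribute to each power. Hence $g=\tilde g$, and the spectra agree.

\emph{Matching two wells.} The top of the spectrum of $\partial^2+\lambda^2f$ is $\lambda^2(\max f+o(1))$. So $f$ and
$\tilde f$ have the same maximum $c_1$, and we may assume $c_1>1$. For $c$ slightly below $c_1$ each of the two functions
has finitely many wells per period. Each well contains exactly one critical point, which is a global maximum. A well $W$ has
the quantum action
\[
  J_W(c,\lambda)=\oint p\,\dd x=\lambda S_W(c)+\lambda^{-1}R_W(c)+O(\lambda^{-3}),
\]
where the contour surrounds the well and
\[
  R_W=-\frac1{12}\,G_W'',\qquad G_W(c)=\int_W\frac{f'^2}{\sqrt{f-c}}\,\dd x .
\]
By the Bohr--Sommerfeld rule \cite{CdV05,CdV11}, $\lambda^2c$ is within $O(\lambda^{-\infty})$ of the spectrum if and only if
$J_W(c,\lambda)$ is within $O(\lambda^{-\infty})$ of $2\pi(\Z+\frac12)$ for some well $W$.

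Fix $c$. Among all wells of $f$ and $\tilde f$ let $W$ be one with the largest $S_W(c)$. By symmetry we may suppose that it
belongs to $f$. For the wells $V$ of $\tilde f$ put $r_V=S_V(c)/S_W(c)\in(0,1]$, and let $d$ be a common denominator of those
$r_V$ that are rational. For large $\nu\in d\Z+\frac12$ define $\lambda$ by $J_W(c,\lambda)=2\pi\nu$. Since the spectra agree,
there is a well $V$, depending on $\nu$, with
\begin{equation}\label{match}
  r_V\nu+\frac{R_V(c)-r_VR_W(c)}{2\pi\lambda}\in\Z+\tfrac12+O(\lambda^{-3}) .
\end{equation}
If $r_V$ is irrational, this holds only for a set of $\nu$ of density zero, by equidistribution. If $r_V<1$ is rational it
fails for large $\nu$, since $r_V\nu\equiv r_V/2$ modulo $1$. So for some $V$ with $r_V=1$ it holds infinitely often, and
then $R_V(c)=R_W(c)$. There are finitely many pairs of wells and uncountably many $c$. By analyticity there is one pair
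$W,V$ for which $S_V=S_W$ and $R_V=R_W$ on a whole interval ending at $c_1$.

\emph{Abel inversion.} The last step follows Colin de Verdi\`ere \cite{CdV11}, see also \cite{GW}. Let $v_1(e),v_2(e)$ be the values of
$|f'|$ at the two points of $W$ where $f=e$, and put $P_\pm=v_1^{\pm1}+v_2^{\pm1}$. Then
\[
  S_W(c)=2\int_c^{c_1}\sqrt{e-c}\;P_-(e)\,\dd e,\qquad G_W(c)=\int_c^{c_1}\frac{P_+(e)}{\sqrt{e-c}}\,\dd e .
\]
The same formulas with tildes hold for $V$. Abel's transform is injective, so $\tilde P_-=P_-$. At an analytic maximum
$v_1/v_2\to1$ and $v_i=O(\sqrt{c_1-e})$. Hence $P_+$ and $\tilde P_+$ are both asymptotic to $4/P_-$, and their difference is
$o(\sqrt{c_1-e})$. Thus $G_V-G_W=o(c_1-c)$. This difference is an affine function because $R_V=R_W$, and so it vanishes.
Therefore $\tilde P_+=P_+$.

The functions $P_\pm$ determine the sum and the product of $v_1$ and $v_2$. So on some interval $\tilde v_1$ coincides with $v_1$
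or with $v_2$. After a translation and possibly a reflection, $f$ and $\tilde f$ then solve the same first order initial
value problem. They agree on an interval, and hence everywhere.
\end{proof}

{\bf Remark:} For smooth potentials with several wells, the reconstruction from the semiclassical spectrum in \cite{CdV11} assumes,
among other things, that the critical values are distinct and that different wells have different period functions.
In the analytic periodic case neither is needed.

\section{Isospectral Liouville Tori}

We can now prove the classification.

\begin{theo}\label{main}
Two real-analytic Liouville tori $M$ and $\tilde M$ have the same Laplace spectrum, counted with multiplicity, if and only if
$\tilde M$ is isometric to $M$ or to $M^*$.
\end{theo}
\begin{proof}
One direction is lemma~\ref{partner}. Let $M$ and $\tilde M$ be isospectral. The integral of the square of the curvature is a
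heat invariant, so if one of them is flat then both are. Isospectral flat two-tori are isometric \cite{BGM}.
We may therefore assume that neither is flat.

Apply lemma~\ref{weights} with $\Lambda_0=\Gamma$. Since $w_1>0$ and $w_2\ge0$ on $\Gamma\cap K$, the set $\cJ_0$ contains
$3$ or $4$. Replacing $\tilde M$ by $\tau\tilde M$ if necessary, we have $I_{\tilde f_i}=I_{f_i}$ for $i=1,2$.
By Theorem~\ref{hill} we can translate and reflect the coordinates on $\tilde M$ so that
\[
  \tilde M=M(f_1,f_2,\tilde\Gamma) .
\]
This changes neither the $I_j$ nor the $w_j$. By \eqref{covol} we have $|\tilde\Gamma|=|\Gamma|$.

Suppose that $I_{f_1}\ne I_{f_2}$. Then $\cJ_0=\{1,3\}$. By lemma~\ref{weights}, all points of $\Gamma\cap K$ outside a set of
density zero lie in $\tilde\Gamma\cup\sigma_0\tilde\Gamma$. The union of two proper subgroups of $\Gamma$ misses a positive proportion of
$\Gamma\cap K$. Hence $\Gamma$ is contained in $\tilde\Gamma$ or in $\sigma_0\tilde\Gamma$. As the covolumes agree,
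$\tilde\Gamma$ is $\Gamma$ or $\sigma_0\Gamma$.

Suppose that $I_{f_1}=I_{f_2}$. Then $\cJ_0=\{1,2,3,4\}$. By Theorem~\ref{hill} we can translate and reflect $y$ on both tori so that
$f_1=f_2$. This function is not constant. If $t$ is its least period, all the $\Gamma_j$ are sublattices of $\Lambda_0=t\Z^2$.
Lemma~\ref{weights} gives
\begin{equation}\label{dihedral}
  \#\{\rho\in\cD:\rho n\in\Gamma\}=\#\{\rho\in\cD:\rho n\in\tilde\Gamma\}
\end{equation}
for almost all $n\in\Lambda_0\cap K$. Both sides are periodic under a sublattice of $\Lambda_0$, so \eqref{dihedral} holds for all
$n$. In Appendix~\ref{app:lat} we show that this forces $\tilde\Gamma=\rho\Gamma$ for some $\rho\in\cD$. Since $f_1=f_2$, the map $\tau$
is an isometry of the metric on the plane. Again $\tilde M$ is isometric to $M$ or to $M^*$.
\end{proof}

{\bf Remarks:}
1) The tori $M$ and $M^*$ are isometric if $\sigma_0\Gamma=\Gamma$, or if one of the $f_i$ is even about some point.
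So within the class of all analytic Liouville tori, the spectrum determines every Liouville metric on $\R^2/(t_1\Z\times t_2\Z)$ and
every torus of revolution.
2) For non-flat tori the proof uses only the area and the singularities of the wave trace. The conclusion therefore already holds if
$\lambda_k-\tilde\lambda_k=O(k^{-\infty})$.
3) Both metrics are assumed to be analytic Liouville metrics. The theorem does not decide whether a metric that is isospectral to a
Liouville metric must itself be one.
4) On a Liouville sphere there is no family in which both coordinates rotate, so the argument does not apply there.

Finally we show that the second alternative in Theorem~\ref{main} is needed. Let
\[
  f(x)=3+\cos x+\sin2x,\qquad \Gamma=\{2\pi(m_1,m_2)\in2\pi\Z^2:\ m_1\equiv m_2\bmod3\},
\]
and take $M=M(f,2f,\Gamma)$, without the normalisation \eqref{norm}. An isometry from $M$ to $M^*$ would be conformal, and would
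lift to a similarity of the plane. Because $|\Gamma|=|\sigma_0\Gamma|$, its linear part $\rho$ is orthogonal, and so the similarity preserves
$f(x)+2f(y)$. The Fourier coefficients of this function at $(\pm1,0)$ and at $(0,\pm1)$ have different moduli, hence $\rho\in\cS$.
The function $f$ is not even about any point, hence $\rho=1$. But $\sigma_0\Gamma\ne\Gamma$. Thus $M$ and $M^*$ are real-analytic
two-tori that are isospectral and not isometric.

\appendix

\section{The Bohr--Sommerfeld Rule}\label{app:BS}

Since multiplicities matter in \eqref{BS}, we recall how it follows from the one-dimensional rule. That rule concerns
$\partial^2+\lambda^2f$ with the Floquet condition $u(x+t)=e^{\ii\theta}u(x)$, where $t$ is a period of $f$. It says that the
eigenvalues $\lambda^2c$ with $c$ in a compact part of $(-\infty,1)$ are given by
\[
  \pm t\,I_f(c,\lambda)\equiv\theta \pmod{2\pi},
\]
with one series of eigenvalues for each sign. The error is $O(\lambda^{-\infty})$, uniformly in $\theta$.

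Let $f_1,f_2$ be non-constant, with least periods $t_1,t_2$. Then $L^2(M)$ splits according to the characters
$(\theta_1,\theta_2)$ of $t_1\Z\times t_2\Z$ that are trivial on $\Gamma$. Let $\mu_{i,k}(E)$ be the ordered eigenvalues of
$\partial^2+Ef_i$ with Floquet angle $\theta_i$. By \eqref{sepqu}, the joint eigenvalues for this character correspond, with multiplicity, to the
pairs $(k,l)$, through
\[
  \mu=\mu_{1,k}(\lambda^2)=-\mu_{2,l}(\lambda^2) .
\]
By the min-max principle the difference quotients of $\mu_{i,k}$ lie between $1$ and $\max f_i$. So each pair gives exactly one solution,
and the solution moves by $O(\lambda^{-\infty})$ when the $\mu_{i,k}$ are replaced by their approximations. Combining the
one-dimensional rules and summing over the characters gives \eqref{BS}. If $f_2\equiv1$ we use the characters of
$t_1\Z\times\R$ instead. The second factor of the eigenfunction is then $e^{\ii\eta y}$, and the second condition is the exact equation
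$\pm\lambda\sqrt{1+c}=\eta$. The case $f_1\equiv1$ is symmetric.

\section{Lattices and the Symmetries of the Square}\label{app:lat}

\begin{lem}
If $|\Gamma|=|\tilde\Gamma|$ and \eqref{dihedral} holds for all $n$, then $\tilde\Gamma=\rho\Gamma$ for some $\rho\in\cD$.
\end{lem}
\begin{proof}
Let $v$ be a shortest non-zero vector of $\Gamma$. After applying an element of $\cD$ to $\tilde\Gamma$, it is also a shortest
non-zero vector of $\tilde\Gamma$. Subtracting $\#\{\rho:\rho n\in\Z v\}$ from \eqref{dihedral} shows that $\Gamma\setminus\Z v$ and
$\tilde\Gamma\setminus\Z v$ meet the same $\cD$-orbits. Let $w$ be a shortest vector of the first set. Then some $\rho w$ is a
shortest vector of the second, and $(v,w)$ and $(v,\rho w)$ are reduced bases of the two lattices. Replacing $\rho$ by $-\rho$ if
necessary we have $\det(v,\rho w)=\det(v,w)$, so that $\rho w-w$ is a multiple of $v$.

If $\rho w=w$ the lattices are equal. Assume that $\rho w\ne w$. Then $\rho\ne-1$, because $v$ and $w$ are independent. Nor is $\rho$ a
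quarter turn, since the lines through $v$ and $w$ would then meet at $45^\circ$, while for a reduced basis the angle is at least
$60^\circ$. So $\rho$ is a reflection. It reverses $\rho w-w$, hence $\rho v=-v$ and $\tilde\Gamma=\rho\Gamma$.
\end{proof}

\end{document}
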